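# The second threshold for cover-free families, and a new bound on their rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $t(d,n)$ be the least number of rows of a $d$-disjunct matrix with $n$ columns. We prove that $t(d,n)=(4+o(1))d^2$ whenever $n/d^2\to\infty$ and $n\le 8d^3$. In this range the Kautz–Singleton construction of 1964 is therefore asymptotically optimal, including its constant, among all zero-error nonadaptive group testing schemes. More generally, for fixed $k$, we show that $n/d^{k+1}\to\infty$ forces $t(d,n)\ge(4k-o(1))d^2$. We also show that the rate of $d$-cover-free families is at most $(0.6904+o(1))\log d/d^2$. This improves the D'yachkov–Rykov bound $(2+o(1))\log d/d^2$ of 1982.

## 1. Introduction

A family of nonempty sets is **$d$-cover-free** if no member is contained in the union of at most $d$ others. Equivalently, its incidence matrix is $d$-disjunct. Let $f(t,d)$ be the largest size of such a family on $t$ points, and put

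$$t(d,n)=\min\{t:f(t,d)\ge n\},\qquad R(d)=\limsup_{t\to\infty}\frac{\log f(t,d)}{t}.$$

Logarithms are natural unless a base is shown, and $a\ll b$ means $a/b\to0$.

The least number of nonadaptive tests that identify any set of at most $d$ positives among $n$ items lies between $t(d-1,n)$ and $t(d,n)$ [9]. Our asymptotic results therefore apply to arbitrary zero-error nonadaptive schemes.

### Previous results

**The first threshold.** Erdős, Frankl and Füredi [3] conjectured that $f(t,d)>t$ forces $t\ge(d+1)^2$. Shangguan and Ge [11] proved $t\ge\frac{15+\sqrt{33}}{24}d^2$. In 2026, Huang and Liu [8] proved $t\ge d^2+d+2$, and Hu and Zhang [7] proved the full conjecture. Thus $t(d,n)=n$ for $n\le(d+1)^2$.

These results say when pooling starts to help. They leave open how many tests are needed once it helps substantially, that is, for $n\gg d^2$.

**Polynomially many items.** The Reed–Solomon construction of Kautz and Singleton [9] gives, for fixed $k\ge1$,

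$$t(d,n)\le\big((k+1)^2+o(1)\big)d^2\qquad\text{for }n\le((k+1)d)^{k+2}.\tag{1}$$

Indeed, take a prime $q>(k+1)d$ with $q\sim(k+1)d$. Take the graphs of all polynomials of degree at most $k+1$ over $\mathbb F_q$, restricted to $(k+1)d+1$ evaluation points. Two such graphs share at most $k+1$ points.

For $n\gg d^{k+1}$, the classical private-subset method [1, 3] gives a lower bound of about $(k+1)d^2/2$. For $d^2\ll n\le 8d^3$, the best bounds I know of were $(1+o(1))d^2\le t(d,n)\le(4+o(1))d^2$.

**The rate.** For an absolute constant $c>0$,

$$\frac{c}{d^2}\le R(d)\le(2+o(1))\frac{\log d}{d^2}.\tag{2}$$

The lower bound comes from random constructions [1, 3]. The upper bound is due to D'yachkov and Rykov [1]. Ruszinkó [10] and Füredi [6] gave combinatorial proofs with constants 8 and 4. (A stronger existence bound is quoted in [11] from [2], which later received an erratum.)

### New results

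**Theorem 1.** *For every integer $k\ge1$ and every $\gamma>0$ there is a constant $K$ such that, for all $d\ge1$, every $d$-cover-free family on at most $(4k-\gamma)d^2$ points has at most $Kd^{k+1}$ members.*

For $k=1$ this matches (1).

**Corollary 2.** *If $n/d^2\to\infty$ and $n\le8d^3$, then*

$$t(d,n)=(4+o(1))d^2.$$

In particular, the optimal number of tests for $d=\lfloor n^\alpha\rfloor$ is now known asymptotically for every $\alpha\ge1/3$. It is $(4+o(1))d^2$ for $1/3\le\alpha<1/2$, and it is $n$ for $\alpha\ge1/2$ by [7].

The asymptotic bounds on $t(d,n)/d^2$ compare as follows.

| Range | Earlier lower bound | Theorem 1 | Upper bound (1) |
|---|---|---|---|
| $d^2\ll n\le(2d)^3$ | 1 | **4** | 4 |
| $d^3\ll n\le(3d)^4$ | 3/2 | **8** | 9 |
| $d^4\ll n\le(4d)^5$ | 2 | **12** | 16 |

Theorem 1 and (1) also show that, for fixed $c$,

$$f(\lfloor cd^2\rfloor,d)=\begin{cases}\Theta(d^2),&0<c<4,\\ \Theta(d^3),&4<c<8,\\ \Theta(d^4),&9<c<12.\end{cases}$$

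So the maximum size jumps by a factor of order $d$ at a second threshold, $t\sim4d^2$.

Our second theorem holds for all $n$. Let $\sigma=\prod_{j\ge1}j^{2^{-j}}=1.66168\ldots$ be Somos' constant.

**Theorem 3.** *For every $\varepsilon>0$ there is $d_0$ such that every $d$-cover-free family with $d\ge d_0$, $n$ members and $t$ points satisfies*

$$\log_d n\le\Big(\frac{\sigma^2}{4}+\varepsilon\Big)\frac{t}{d^2}+4.$$

*Consequently $R(d)\le(\sigma^2/4+o(1))\log d/d^2$, where $\sigma^2/4=0.6903\ldots$.*

To my knowledge, this is the first improvement of the leading constant in the upper bound of (2). The factor $\log d$ between the two sides of (2) remains open. Section 6 relates it to a problem about constant-weight codes.

### Method

Suppose first that the members have size about $jd$ and meet pairwise in at most $j$ points. Restrict to the members through $k$ common points. The Johnson bound then gives roughly $j\ge k+(jd)^2/t$, so

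$$t\gtrsim \frac{j^2d^2}{j-k}\ge4kd^2.$$

A general cover-free family satisfies no such intersection condition, and covering numbers can be much larger than their fractional relaxations.

Section 2 overcomes this by attaching approximately additive *prices* to any subadditive function. The prices are influences in a suitable product measure, computed as in the Margulis–Russo formula. This lemma takes the place of the nibble [5], and it permits strong correlations inside small blocks. Section 3 constructs the blocks, and Section 4 runs the Johnson argument on the prices. The last step averages reciprocal degrees, a device also used by Hu and Zhang [7].

The proof of Theorem 3 is independent of these sections. It uses non-oblivious local search, an idea from approximation algorithms (see Filmus and Ward [4]).

A subset of a member is **private** if no other member contains it.

## 2. Prices for subadditive functions

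**Lemma 4.** *For every $\varepsilon\in(0,1)$ and integer $L\ge1$ there is $\Delta$ with the following property.*

*Let $X$ be a nonempty finite set, partitioned into blocks of size at most $L$. Let $\theta:2^X\to[0,\infty)$ be monotone and subadditive, with $\theta(S)\le|S|$ for all $S$. Then there exist*

- *a monotone function $\mu$ on the subsets of the blocks, with $0\le\mu(J)\le|J|$, and*
- *a graph $H$ on $X$ with at most $\Delta|X|$ edges, each joining two different blocks,*

*such that the following hold. Here sums over $C$ range over the blocks, and*

$$b(C)=\min\Big\{\mu(C),\ \sum_{v\in C}\mu(\{v\})\Big\}.$$

**(a)** $\sum_C b(C)\ge\theta(X)-\varepsilon|X|$.

**(b)** *If $T\subseteq X$ contains no edge of $H$ and $|T|\le L$, then $\sum_C\mu(T\cap C)\le\theta(T)+\varepsilon$.*

*Proof.* Put $M=2L$ and $\eta=\varepsilon/(4M)$. Consider the compact set of parameters $s,(\alpha_C),(\beta_C)$ satisfying

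$$\alpha_C,\beta_C\ge\eta,\qquad \alpha_C+\beta_C=s\le1/M\qquad\text{for all blocks }C.$$

Given such parameters, form a random set $N\subseteq X$ by choosing $N\cap C$ independently for each block:

- it is $C$ with probability $\alpha_C$;
- it is $\{v\}$ with probability $\beta_C$, for each $v\in C$;
- it is empty with the remaining probability, which is at least $1-Ls\ge1/2$.

If $|C|=1$, the first two probabilities add. Every point lies in $N$ with probability $s$. Put $F=\mathbb E\,\theta(N)$, a polynomial in the $\alpha_C$ and $\beta_C$, and put $\tau=\theta(X)-\varepsilon|X|$.

*Choosing the measure.* At $s=2\eta$ we have

$$F-s\tau\le s(1+\varepsilon)|X|<\varepsilon|X|/M.$$

At $s=1/M$ there is a random partition of $X$ into $M$ parts, each distributed as $N$. To construct it, treat the blocks independently. With probability $M\alpha_C$, put all of $C$ into a uniformly random part. Otherwise, assign the points of $C$ to the parts by a uniformly random injection. Subadditivity gives $MF\ge\theta(X)$, and so

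$$F-s\tau\ge\varepsilon|X|/M.$$

Now fix parameters minimizing $F-s\tau$. By the last two displays, they have $s<1/M$.

*The prices.* Call a set an *atom* if it is a block or a singleton. For an atom $J$ in the block $C$, define

$$g_J=\theta\big((N\setminus C)\cup J\big)-\theta(N\setminus C),\qquad \mu(J)=\mathbb E\,g_J.$$

Then $0\le g_J\le|J|$. Put $\mu(\emptyset)=0$. For every remaining subset $J$ of a block, put $\mu(J)=\max_{v\in J}\mu(\{v\})$. The function $\mu$ is monotone because $\theta$ is.

*Proof of (a).* We have

$$\frac{\partial F}{\partial\alpha_C}=\mu(C),\qquad \frac{\partial F}{\partial\beta_C}=\sum_{v\in C}\mu(\{v\}).$$

Since $s<1/M$, we may increase $s$ while increasing, in each block, whichever of $\alpha_C,\beta_C$ has the smaller derivative. The derivative of $F-s\tau$ in this direction is $\sum_Cb(C)-\tau$. It is nonnegative by minimality.

*The graph.* Fix an atom $J\subseteq C$. Let $I$ be a set of at most $L$ blocks other than $C$. Call $I$ *influential for $J$* if some event $A$, prescribing $N\cap C'$ to be a given atom or the empty set for each $C'\in I$, satisfies

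$$\big|\mathbb E[g_J\mid A]-\mu(J)\big|>\varepsilon/L.$$

Every such event has probability at least $\eta^L$.

Suppose $I_1,\dots,I_m$ are pairwise disjoint and influential, with events $A_1,\dots,A_m$. These events are independent. Hence the functions $(\mathbf 1_{A_i}-\mathbb P(A_i))/\sqrt{\mathbb P(A_i)}$ are orthogonal, and each has norm at most 1. Bessel's inequality gives

$$L^2\ge\mathbb E\,g_J^2\ge\sum_i\mathbb P(A_i)\big(\mathbb E[g_J\mid A_i]-\mu(J)\big)^2\ge m\,\eta^L\varepsilon^2/L^2.$$

Let $E_J$ be the union of a maximal collection of pairwise disjoint influential sets. It consists of at most $L^5/(\varepsilon^2\eta^L)$ blocks, and it meets every set that is influential for $J$.

For every atom $J\subseteq C$, join each point of $C$ to each point of each block in $E_J$. This defines $H$. There are at most $2|X|$ atoms, so we may take $\Delta=2L^7/(\varepsilon^2\eta^L)$.

*Proof of (b).* Whenever $T\cap C$ is neither empty nor an atom, replace it by a point of largest price in it. This preserves the left side of (b) and does not increase $\theta(T)$. So we may assume that $T=J_1\cup\dots\cup J_r$, where $r\le L$ and the $J_i$ are atoms in distinct blocks $C_i$.

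Since $T$ contains no edge of $H$, the set $\{C_j:j\ne i\}$ avoids $E_{J_i}$. It is therefore not influential for $J_i$. Put $N'=N\setminus\bigcup_jC_j$. The quantity

$$\mathbb E\big[\theta(N'\cup J_1\cup\dots\cup J_i)-\theta(N'\cup J_1\cup\dots\cup J_{i-1})\big]$$

is the expectation of $g_{J_i}$ conditioned on $N\cap C_j=J_j$ for $j<i$ and $N\cap C_j=\emptyset$ for $j>i$. So it is at least $\mu(J_i)-\varepsilon/L$. Summing over $i$ and using subadditivity,

$$\sum_i\mu(J_i)-\varepsilon\le\mathbb E\big[\theta(N'\cup T)-\theta(N')\big]\le\theta(T).\qquad\blacksquare$$

## 3. Cores and blocks

Fix $k\ge1$ and $\varepsilon\in(0,1/10)$, and put

$$B=4k/\varepsilon,\qquad L=\lceil B/\varepsilon\rceil.$$

Consider a sequence of $d$-cover-free families $\mathcal F$, with $n$ members on $t$ points, such that

$$d\to\infty,\qquad t\le4kd^2,\qquad n/d^{k+1}\to\infty.\tag{3}$$

In particular, $t=o(n)$. In Sections 3 and 4, implicit constants may depend on $k$, $\varepsilon$ and the sequence, and $d$ is assumed large.

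For $x\in\mathcal F$ and $S\subseteq x$, let $\theta_x(S)$ be the least number of members of $\mathcal F\setminus\{x\}$ that cover $S$. This always refers to the original family $\mathcal F$. We have $\theta_x(x)>d$. If $x$ has no private point, then $\theta_x$ is monotone and subadditive, and $\theta_x(S)\le|S|$.

**Lemma 5.** *After passing to a subsequence, there is a subfamily $\mathcal G\subseteq\mathcal F$ of at least $n/2$ members, none with a private point, such that each $x\in\mathcal G$ has a **core** $X_x\subseteq x$, partitioned into **blocks**, with the following properties.*

1. *$|X_x|\le Bd$ and $\theta_x(X_x)\ge(1-3\varepsilon)d$.*
2. *$|X_x\cap X_y|<L$ for $x\ne y$.*
3. *Every block has fewer than $L$ points, and only $O(d^2)$ different sets occur as blocks.*
4. *Two points in different blocks of one core lie together in $o(n/d)$ cores, uniformly over all such pairs.*

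*Proof.* **Step 1: sizes and intersections.** As long as some member has more than $Bd$ points outside the union of the members already selected, select it. At most $t/(Bd)\le\varepsilon d$ members are selected.

Discard the selected members and the at most $t$ members having a private point. Let $\mathcal F'$ be the remaining family, of size $(1-o(1))n$. For $x\in\mathcal F'$, let $Y_x$ be the part of $x$ outside the selected members. Then $|Y_x|\le Bd$.

As long as some $y\in\mathcal F\setminus\{x\}$ has $|y\cap Y_x|\ge L$, replace $Y_x$ by $Y_x\setminus y$. This happens at most $Bd/L\le\varepsilon d$ times for each $x$. Afterwards,

$$|Y_x|\le Bd,\qquad\theta_x(Y_x)\ge(1-2\varepsilon)d,\qquad|Y_x\cap Y_y|<L\quad(x\ne y).$$

**Step 2: graphs of popular pairs.** Let $p(J)$ be the fraction of $x\in\mathcal F'$ with $J\subseteq Y_x$. Average $|Y_x\cap Y_y|$ and $\binom{|Y_x\cap Y_y|}{2}$ over independent uniform $x,y\in\mathcal F'$. This gives

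$$\sum_vp(\{v\})^2\le L+\frac{Bd}{|\mathcal F'|}\le2L,\qquad \sum_{|J|=2}p(J)^2\le\binom L2+\frac{B^2d^2}{|\mathcal F'|}\le L^2.$$

For $j\ge1$, let $\Gamma_j$ be the graph of pairs $J$ with $p(J)\ge1/(jd)$. It has at most $L^2j^2d^2$ edges. Let $W_j$ be its set of vertices of degree greater than $\Delta_j$. Then $|W_j|\le2L^2j^2d^2/\Delta_j$. By Cauchy–Schwarz, we can choose the constants $\Delta_j$, independently of $d$, so that

$$\sum_{v\in W_j}p(\{v\})\le\sqrt{2L|W_j|}\le2^{-j}\varepsilon d/10.$$

Put $W=\bigcup_jW_j$ and $G_j=\Gamma_j-W$. The average of $|Y_x\cap W|$ is at most $\varepsilon d/10$. The graphs $G_j$ increase with $j$, and $G_j$ has maximum degree at most $\Delta_j$.

For fixed $j$, the graph $G_j$ has $O_j(t)=o(n)$ connected vertex sets of size at most $L$. Every $L$-set lies in at most one $Y_x$. Hence, for all but $o(n)$ members $x$, every component of $G_j[Y_x\setminus W]$ has fewer than $L$ points.

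**Step 3: choosing a scale.** Let $e_jd$ be the average number of edges of $G_j$ inside $Y_x$. If all components have fewer than $L$ points, there are at most $LBd$ such edges. In every case there are at most $\Delta_jBd$. Thus $e_j\le LB+o(1)$ for each fixed $j$.

Pass to a subsequence along which every $e_j$ converges, say to $\bar e_j$. These limits are nondecreasing in $j$ and at most $LB$. Fix $j_0$ with

$$\sup_j\bar e_j-\bar e_{j_0}<\varepsilon/20.$$

Let $j_1$ be the largest $j\le d$ with $e_j-e_{j_0}\le\varepsilon/20$. Then $j_1\to\infty$.

Obtain $X_x$ from $Y_x$ by deleting the points of $W$, and both ends of every edge of $G_{j_1}\setminus G_{j_0}$ lying inside $Y_x$. On average, at most $\varepsilon d/5$ points are deleted.

Discard the members that lose more than $\varepsilon d$ points; these are at most a fifth of $\mathcal F'$. Also discard the $o(n)$ members for which $G_{j_0}[Y_x\setminus W]$ has a component with at least $L$ points. Let $\mathcal G$ be the remaining family. Let the blocks of $X_x$ be the components of $G_{j_0}[X_x]$.

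Properties 1 and 2 follow from Step 1 and $\theta_x(S)\le|S|$. Property 3 holds because blocks are connected sets of size less than $L$ in the bounded-degree graph $G_{j_0}$. For Property 4, two points in different blocks of $X_x$ lie outside $W$ and are nonadjacent in $G_{j_1}$. So they lie together in at most $n/(j_1d)=o(n/d)$ cores. $\blacksquare$

## 4. Proof of Theorem 1

Suppose the theorem fails for some $k$ and $\gamma$. Then there is a sequence of $d$-cover-free families with $t\le(4k-\gamma)d^2$ and $n/d^{k+1}\to\infty$. Since $n\le2^t$, we have $d\to\infty$, so (3) holds. Fix $\varepsilon\in(0,1/10)$ so small that

$$\frac{4k(1-5\varepsilon)^2}{(1+\varepsilon)(1+2\varepsilon)^2}>4k-\gamma,\tag{4}$$

and apply Lemma 5.

**Step 1: prices.** For each $x\in\mathcal G$, apply Lemma 4 to $\theta_x$ on $X_x$, with parameters $\varepsilon/B$ and $L$. We obtain $\mu_x$, $b_x$ and a graph $H_x$ with $O(d)$ edges, where

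$$\sum_Cb_x(C)\ge(1-4\varepsilon)d.$$

For $x,y\in\mathcal G$, put

$$\Phi(x,y)=\sum_{C\text{ a block of }X_x}\mu_x(C\cap X_y).$$

Call an ordered pair $(x,y)$ of distinct members *bad* if $X_y$ contains an edge of $H_x$. By Property 4, there are at most $n\cdot O(d)\cdot o(n/d)=o(n^2)$ bad pairs.

For $x\ne y$, we have $\theta_x(X_x\cap X_y)\le1$ and $|X_x\cap X_y|<L$. So Lemma 4(b) and the bound $\mu_x(J)\le|J|$ give

$$\Phi(x,y)\le\begin{cases}1+\varepsilon,&\text{if }x\ne y\text{ and }(x,y)\text{ is not bad},\\ L,&\text{if }(x,y)\text{ is bad},\\ Bd,&\text{if }x=y.\end{cases}\tag{5}$$

**Step 2: fixing $k$ heavy blocks.** Put $h=\lfloor\varepsilon d/L\rfloor$. Each core has at least $(1-3\varepsilon)d/L>h$ blocks. Call the $h$ blocks of $X_x$ with the largest values of $b_x$ *heavy*, breaking ties arbitrarily. Call the others *light*. Let $m_x$ be the least value of $b_x$ on a heavy block. Since $b_x(C)\le L$ for every block,

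$$b_x(C)\le m_x\ \text{ for light }C,\qquad\sum_{C\text{ light}}b_x(C)\ge(1-5\varepsilon)d.\tag{6}$$

For a set $a$ of $k$ blocks, let $\mathcal G_a$ consist of the members for which every element of $a$ is a heavy block. By Property 3, there are $O(d^{2k})$ choices of $a$. Moreover,

$$\sum_a|\mathcal G_a|=|\mathcal G|\binom hk=\Theta(nd^k).$$

By Cauchy–Schwarz, $\sum_a|\mathcal G_a|^2=\Omega(n^2)$.

Let $\beta_a$ be the number of bad pairs in $\mathcal G_a$. Two distinct members have fewer than $L$ common blocks, so they lie together in at most $L^k$ of the classes $\mathcal G_a$. Therefore

$$\sum_a\big(L\beta_a+Bd\,|\mathcal G_a|\big)=o(n^2)+O(nd^{k+1})=o(n^2).$$

It follows that some nonempty class $\mathcal A=\mathcal G_a$ satisfies $L\beta_a+Bd|\mathcal A|=o(|\mathcal A|^2)$.

From now on, $y$ is a uniformly random member of $\mathcal A$. By (5), each $x\in\mathcal A$ satisfies

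$$\mathbb E_y\Phi(x,y)\le1+\varepsilon+\delta_x,$$

where the numbers $\delta_x\ge0$ have average $o(1)$ over $\mathcal A$.

**Step 3: choosing one member.** Put $q_v=\mathbb P_y(v\in X_y)$. Then

$$\frac1{|\mathcal A|}\sum_{x\in\mathcal A}\ \sum_{v\in X_x}\frac1{q_v}=|\{v:q_v>0\}|\le t.$$

By Markov's inequality, the inner sum is at most $(1+\varepsilon)t$ for at least a fraction $\varepsilon/(1+\varepsilon)$ of $\mathcal A$. Only a fraction $o(1)$ of $\mathcal A$ has $\delta_x>\varepsilon$. We can therefore fix $x\in\mathcal A$ with

$$\sum_{v\in X_x}\frac1{q_v}\le(1+\varepsilon)t,\qquad\mathbb E_y\Phi(x,y)\le1+2\varepsilon.\tag{7}$$

**Step 4: the final inequality.** Write $m=m_x$. For each block $C$ of $X_x$, put

$$w_C=\mathbb E_y\,\mu_x(C\cap X_y),\qquad\rho_C=\sum_{v\in C}\frac1{q_v}.$$

Each of the $k$ blocks $C\in a$ lies in the core of every member of $\mathcal A$. For these blocks, $w_C=\mu_x(C)\ge b_x(C)\ge m$. Hence (7) gives

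$$\sum_{C\text{ light}}w_C\le1+2\varepsilon-km.\tag{8}$$

Since $\mu_x$ is monotone, $w_C\ge q_v\,\mu_x(\{v\})$ for every $v\in C$. Thus

$$b_x(C)\le\sum_{v\in C}\mu_x(\{v\})\le w_C\rho_C.$$

A light block also has $b_x(C)\le m$, so $b_x(C)\le\sqrt{m\,w_C\rho_C}$. By (6), (7), (8) and Cauchy–Schwarz,

$$(1-5\varepsilon)^2d^2\le m\Big(\sum_{C\text{ light}}w_C\Big)\Big(\sum_{C\text{ light}}\rho_C\Big)\le m(1+2\varepsilon-km)(1+\varepsilon)t\le\frac{(1+2\varepsilon)^2(1+\varepsilon)}{4k}\,t.$$

By (4), this contradicts $t\le(4k-\gamma)d^2$. $\blacksquare$

## 5. Proof of Theorem 3

We use the standard fact that $\mathbb R^m$ contains at most $m+1$ vectors with pairwise strictly negative inner products.

For $\ell\ge0$, put

$$\sigma_\ell=\prod_{j\ge1}(\ell+j)^{2^{-j}},\qquad u_\ell=\sigma/\sigma_\ell.$$

We have $\sigma_0=\sigma$ and $\sigma_{\ell-1}^2=\ell\sigma_\ell$. Therefore

$$1=u_0>u_1>\dots>0,\qquad\ell\,u_{\ell-1}^2=\sigma u_\ell\quad(\ell\ge1).\tag{9}$$

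Let $\mathcal F$ be $d$-cover-free with $n\ge2$ members on $t$ points, where $d$ is large. Put

$$s=\lceil d/\log d\rceil,\qquad D=d-s,\qquad\alpha=\frac{\sigma}{2D},\qquad k=\Big\lfloor\frac{\alpha^2t}{(1-\alpha)^2}\Big\rfloor+1.$$

Then $1\le k\le t$.

**Step 1: a vector for each member.** Fix $x\in\mathcal F$. For a sequence $y_1,\dots,y_D\in\mathcal F\setminus\{x\}$, with repetitions allowed, let $\ell_v$ be the number of indices $i$ with $v\in y_i$. Choose the sequence to maximize

$$\Psi=\sum_{v\in x}\ \sum_{0\le j<\ell_v}u_j^2.$$

Define $g_x\in\mathbb R^t$ by $g_x(v)=u_{\ell_v}$ for $v\in x$, and $g_x(v)=0$ otherwise.

Let $S_x=\{v\in x:\ell_v=0\}$. Then $g_x=1$ on $S_x$. Since $D+s=d$, the set $S_x$ cannot be covered by $s$ or fewer members other than $x$. In particular, it is nonempty.

Let $y\ne x$ be a member. Removing $y_i$ from the sequence decreases $\Psi$ by $\sum_{v\in x\cap y_i}u_{\ell_v-1}^2$. Inserting $y$ in its place then increases $\Psi$ by at least $\sum_{v\in x\cap y}u_{\ell_v}^2$, because $(u_\ell)$ is decreasing. By maximality, the increase is at most the decrease. Averaging over $i$ and using (9),

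$$\sum_{v\in x\cap y}g_x(v)^2\le\frac1D\sum_{v\in x:\ \ell_v\ge1}\ell_v\,u_{\ell_v-1}^2\le2\alpha\|g_x\|_1.$$

Add the same inequality with $x$ and $y$ exchanged, and use $2ab\le a^2+b^2$. This gives $\langle g_x,g_y\rangle\le\alpha(\|g_x\|_1+\|g_y\|_1)$. So the vectors $z_x=g_x-\alpha\mathbf 1$ satisfy

$$\langle z_x,z_y\rangle\le\alpha^2t\qquad(x\ne y).\tag{10}$$

**Step 2: every $k$-set lies in $S_x$ for at most $t$ members $x$.** Fix a $k$-set $A$ and consider the members with $A\subseteq S_x$. The coordinates in $A$ contribute $k(1-\alpha)^2>\alpha^2t$ to each inner product $\langle z_x,z_y\rangle$. By (10), deleting these coordinates leaves vectors in $\mathbb R^{t-k}$ with pairwise strictly negative inner products. There are at most $t-k+1\le t$ of them.

**Step 3: counting.** If $|S_x|>sk$, then $S_x$ has at least $s^k$ subsets of size $k$. By Step 2, the number of such members is at most

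$$t\binom tks^{-k}\le t\,\frac{(2t/s)^k}{k!}.$$

For the other members we count private subsets, as in [3]. Put $j=\lceil|S_x|/s\rceil\le k$. Cover $S_x$ by $s$ of its $j$-subsets, with repetitions allowed, and apply a uniformly random permutation of $S_x$. At least one of the $s$ images is always a private subset of $x$. Hence at least a fraction $1/s$ of the $j$-subsets of $S_x$ are private.

At most $t$ members have $j=1$. For $j\ge2$ we have $|S_x|\ge sj/2$, so $x$ has at least $(s/2)^j/s$ private $j$-subsets. Thus at most $s(2t/s)^j/j!$ members have this value of $j$.

Since $k>\alpha^2t$, we have $t\le2d^2k$. So $2t/s\le\Lambda k$, where $\Lambda=4d\log d$. Adding the counts,

$$n\le t+(t+s)\sum_{j=0}^k\frac{(\Lambda k)^j}{j!}\le(2t+s)(e\Lambda)^k\le5d^2k\,(4ed\log d)^k.$$

Hence $\log_dn\le2+(1+o(1))k$. Also $k\le(\sigma^2/4+o(1))\,t/d^2+1$. Both error terms depend only on $d$, and the theorem follows. $\blacksquare$

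## 6. The remaining logarithmic gap

Let $P(r)$ be the largest asymptotic rate of families of equal-sized sets in which $|x\cap y|<|x|/r$ for all $x\ne y$. These are constant-weight codes, and clearly $P(d)\le R(d)$. A greedy argument gives a near converse.

**Proposition 6.** *For all large $d$, $\ R(d)\le P\big(d/(3\log\log d)\big)$.*

*Proof.* Fix a large $d$, and take $d$-cover-free families whose rates tend to $R(d)$ as $t\to\infty$. Put

$$r=\frac{d}{3\log\log d},\qquad a=\Big\lceil\frac{t}{(d\log d)^2}\Big\rceil,\qquad\varphi(s)=\max\Big\{\frac sr,\frac{s^2}t\Big\}.$$

At most $(et/a)^a=\exp\big(O(t/(d^2\log d))\big)$ members have a private subset of size at most $a$. By the lower bound in (2), discarding them does not change the rate.

For a remaining member $x$, start with $S=x$. While $|S|>ar$ and some other member covers at least $\varphi(|S|)$ points of $S$, remove those points. Since $\varphi$ is increasing, the number of steps is at most

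$$1+\int_{ar}^\infty\frac{ds}{\varphi(s)}=1+r+r\log\frac{t}{ar^2}\le\Big(\frac23+o_d(1)\Big)d.$$

A subset of $x$ of size at most $ar$ can be covered by $\lceil r\rceil$ other members of the original family. Since $x$ cannot be covered by $d$ others, the process must stop at a set $S_x$ with $|S_x\cap y|<\varphi(|S_x|)\le|S_x|$ for all $y\ne x$. In particular, the sets $S_x$ are distinct.

Keep a fraction at least $1/t$ of them that share a common size $s$. If $\varphi(s)=s^2/t$, the vectors $\mathbf 1_{S_x}-(s/t)\mathbf 1$ have pairwise negative inner products. This is impossible for exponentially many vectors. Hence $\varphi(s)=s/r$, and the kept sets form the required code. $\blacksquare$

Thus, if the Gilbert–Varshamov order $P(r)=\Theta(r^{-2})$ is correct, then $R(d)=O((\log\log d)^2/d^2)$. Conversely, any bound $R(d)=o(\log d/d^2)$ would give the same bound for these codes.
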